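\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\mA}{\mathcal A}
\newcommand{\mE}{\mathcal E}
\newcommand{\mH}{\mathcal H}
\newcommand{\mK}{\mathcal K}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mS}{\mathcal S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Cent}{\on{Cent}}
\newcommand{\Hom}{\on{Hom}}
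\newcommand{\el}{\on{ell}}
\newcommand{\EP}{\on{EP}}
\newcommand{\tW}{\widetilde W}

\begin{document}
\title{The depth zero stable Bernstein center of a split $p$-adic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split connected reductive group over a $p$-adic field $F$, with $p$ large. We prove the depth zero stable Bernstein center conjecture for $G$: the stable elements of the depth zero Bernstein center form an algebra, isomorphic to the ring of functions on the stack of tame Langlands parameters. We also show that the depth zero discrete series is partitioned into packets indexed by the tame discrete parameters, and that each packet supports exactly one stable character up to a scalar. The main step is a count of the elliptic characters of depth zero on all inner forms of $G$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

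\section{Introduction}

\subsection{The stable Bernstein center conjecture}
Let $G$ be a split connected reductive group over a non-archimedean local field $F$. Write $Z^0(G(F))$ for the depth zero part of the Bernstein center, and $Z^{st,0}(G(F))$ for the subspace of elements which are stable as distributions. The depth zero stable Bernstein center conjecture, as stated by Chen \cite{C}, predicts an isomorphism of algebras
\begin{equation}\label{conj}
\mO(\Loc^t_{\hat G,F})\simeq Z^{st,0}(G(F)),
\end{equation}
where $\Loc^t_{\hat G,F}$ is the stack of tame Langlands parameters. It contains the depth zero case of the conjecture of Bezrukavnikov--Kazhdan--Varshavsky \cite{BKV} that the stable elements form a subalgebra.

Previous work on general groups constructs elements of the right hand side. The depth zero projector is stable by \cite{BKV}. Extending that method, Chen \cite[Theorem 1.5]{C} constructed, for simply connected $G$, embeddings
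\[
\Psi:\lim_{P}Z^{st}(L_P(\bbF_q))\to Z^0(G(F)),\qquad \zeta:Z^{st}(G(\bbF_q))\to Z^0(G(F))
\]
of finite dimensional algebras attached to the reductive quotients $L_P$ of the parahoric subgroups. Bhattacharya--Chen \cite{BC} identified $Z^0(G(F))$ with a limit of parahoric Hecke algebras. Bhattacharya--Li \cite{BL} proved the stability of the projectors attached to strongly regular Deligne--Lusztig parameters. For $p$-adic $F$, Hansen \cite{Ha} proved that all the central elements constructed by Fargues--Scholze \cite{FS} are stable, and Cotner and Feng \cite{Co,CF} computed the Fargues--Scholze parameters of depth zero representations on inertia.

What remains is to show that there are no other stable elements. Varma \cite{V} describes the stable center under the assumption that tempered $L$-packets exist and account for all stable tempered characters. For general $G$ this assumption has not been available in depth zero, where packets may mix singular supercuspidal representations with non-supercuspidal ones. In this paper we prove the necessary statement on packets and deduce \eqref{conj}.

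\subsection{Main results}
From now on $F$ is a finite extension of $\bbQ_p$. The condition that $p$ be \emph{large for $G$} is defined in Section \ref{large}. It holds when $p\geq c\,(2+v_F(p))$, for a constant $c$ depending only on the root datum of $G$. Write $\lambda_\pi$ for the Fargues--Scholze parameter of an irreducible representation $\pi$. Let
\[
\phi:\mO(\Loc^t_{\hat G,F})\to Z^0(G(F))
\]
be the algebra map for which $\phi(f)$ acts on each irreducible $\pi$ of depth zero by $f(\lambda_\pi)$.

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $G$ be split and let $p$ be large for $G$. Then $\phi$ is injective and its image is $Z^{st,0}(G(F))$. In particular $Z^{st,0}(G(F))$ is a unital subalgebra of $Z^0(G(F))$, and \eqref{conj} holds.
\end{thm}

For a tame discrete parameter $\varphi:W_F\times\SL_2\to\hat G$ with semisimplification $\lambda_\varphi$, let $\Pi_\varphi$ be the set of discrete series representations $\pi$ of depth zero with $\lambda_\pi=\lambda_\varphi$. Put
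\[
\Theta_\varphi=\sum_{\pi\in\Pi_\varphi}d(\pi)\Theta_\pi,
\]
where $d(\pi)$ is the formal degree and $\Theta_\pi$ is the character.

\begin{thm}[Theorem \ref{packets}]\label{intro packets}
Under the same assumptions, the sets $\Pi_\varphi$ are non-empty and partition the depth zero discrete series. The $\Theta_\varphi$ form a basis of the space of stable linear combinations of depth zero discrete series characters.
\end{thm}

We prove Theorem \ref{intro packets} by counting dimensions. Suppose that $G$ has connected center, and fix a central character $\omega$. The characters $\Theta_\varphi$ of the split elliptic endoscopic groups of $G$ transfer to linearly independent elliptic characters of depth zero on the union of the inner forms $G_b$ of $G$. These transfers are indexed by a set $\mE(G,\omega)$ of \emph{elliptic pairs} $(\varphi,\kappa)$. The following bound shows that they exhaust the elliptic characters, so that no further stable character can exist.

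\begin{thm}[Theorem \ref{count}]\label{intro count}
Let $G$ be split with connected center, and let $p$ be arbitrary. Let $\mR(G_b,\omega)$ be the space of restrictions to the elliptic set of depth zero virtual characters of $G_b(F)$ with central character $\omega$. Then
\[
\sum_b\dim\mR(G_b,\omega)\leq|\mE(G,\omega)|.
\]
\end{thm}

As an application we decide which of the elements given by Chen's formula for $\Psi$ are stable.

\begin{thm}[Theorem \ref{application}]
Let $G$ be split, semisimple and simply connected, and let $p$ be large for $G$. An element in the image of $\Psi$ is stable if and only if it is in the image of $\zeta$.
\end{thm}

\begin{remark}
The stability of the image of $\phi$, and hence of $\zeta$, follows from \cite{Ha,CF,W2}, and the injectivity of $\phi$ follows quickly from \cite{Co,CF}. The new assertion in Theorem \ref{intro main} is surjectivity. The results we rely on are stated in Sections \ref{review} and \ref{elliptic}. Two of them, Theorems \ref{CF} and \ref{SX}, are quoted from arXiv preprints.
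\end{remark}

\begin{remark}
Several ideas used below come from other work. The passage from packets to the center through the Plancherel formula is due to Shahidi \cite[Section 9]{Sh} and Varma \cite{V}. Waldspurger \cite{W3} determines spaces of stable functions on Lie algebras by comparing dimensions across endoscopic groups. Elliptic pairs come from the elliptic theory of unipotent representations \cite{R,ACR}. Lemma \ref{EP} adapts an argument of Opdam--Solleveld \cite{OS}. Proposition \ref{to unipotent} is a numerical form of the reduction from depth zero to unipotent representations, which is modeled on Lusztig's Jordan decomposition; compare Zhu's tame categorical correspondence \cite{Z}, which we do not use.
\end{remark}

\subsection{Further directions}
We do not prove \eqref{conj} for small $p$ or in equal characteristic, and we do not address the geometric surjectivity conjecture \cite[Conjecture 1.4]{C}. Apart from the condition $p\nmid|W|$, the bound on $p$ enters only through Waldspurger's theorem that endoscopy respects depth zero. Characteristic zero is needed for the results of Arthur, Hansen and Waldspurger.

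\subsection{Organization}
Section \ref{notations} fixes notation, and Section \ref{review} recalls results on stability and parameters. In Section \ref{construction} we construct the stable characters $\Theta_\varphi$. In Section \ref{elliptic} we bound the space of elliptic characters. In Section \ref{center} we prove the theorems on packets and on the center. Section \ref{applications} contains the application to $\Psi$.

\section{Notations}\label{notations}

\subsection{Groups and representations}
Let $\varpi$ be a uniformizer of $F$ and $\bbF_q$ the residue field. Representations and dual groups are complex. We fix $\overline\bbQ_\ell\simeq\bbC$ and use the positive square root of $q$. For a split group $G$ we fix a split maximal torus $T$ and a Borel subgroup containing it. We write $W$ for the Weyl group, $Z_G$ for the center and $A_G$ for its identity component. Normalized parabolic induction is denoted by $i_M^G$.

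``Discrete series'' means irreducible and essentially square-integrable. For a character $\omega$ of $A_G(F)$, let $\Pi^0_2(G,\omega)$ be the finite set of depth zero discrete series on which $A_G(F)$ acts by $\omega$. A \emph{virtual character} is a finite complex linear combination of irreducible characters. It is stable exactly when it is constant on strongly regular stable classes. The \emph{elliptic set} is the set of strongly regular elliptic elements. We write $\mS(G,\omega)$ for the space of stable virtual characters in the span of $\Pi^0_2(G,\omega)$.

An element $z$ of the Bernstein center acts on an irreducible $\pi$ by a scalar $z(\pi)$. For an irreducible representation $\sigma$ of a Levi subgroup $M(F)$, we write $z(\sigma)$ for the scalar by which $z$ acts on $i_M^G\sigma$. Let $e^0$ be the depth zero projector.

Call $h\in C_c^\infty(G(F))$ \emph{unstable} if its strongly regular stable orbital integrals vanish. The element $z$ is \emph{stable} if the distribution $\nu_z:h\mapsto (zh)(1)$ kills the unstable functions. It is \emph{very stable} if $zh$ is unstable whenever $h$ is. The very stable elements form an algebra, and they preserve the space of stable virtual characters. They are stable, because $h\mapsto h(1)$ is a stable distribution \cite{Ko}.

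\subsection{Parameters}\label{parameters}
Choose topological generators $\iota,\Fr$ of the tame Weil group, where $\iota$ generates tame inertia, $\Fr\,\iota\,\Fr^{-1}=\iota^q$, and $\Fr$ corresponds to $\varpi^{\pm1}$ in class field theory. The choice of $\iota$ allows us to regard Deligne--Lusztig parameters as classes in $\hat T$. We normalize this so that for a split torus the Deligne--Lusztig parameter is the value at $\iota$ of the Langlands parameter. An irreducible $\pi$ of depth zero then has a Deligne--Lusztig parameter $\theta(\pi)\in\hat T/W$, read off from any constituent of $\pi^{P^+}\neq0$. Here $P$ is a parahoric subgroup and $P^+$ is its pro-unipotent radical.

Let $X^t(G)$ be the set of conjugacy classes of tame semisimple parameters $\lambda:W_F\to\hat G$. Call $\lambda$ \emph{irreducible} if it factors through no proper Levi subgroup. Every $\lambda$ comes from an irreducible $\lambda_M\in X^t(M)$ for a Levi subgroup $M$, and the pair $(M,\lambda_M)$ is unique up to conjugacy \cite[3.6]{Bo}. By \cite[Section 6.3]{DHKM}, $\mO(\Loc^t_{\hat G,F})$ is the ring of those functions on $X^t(G)$ which are regular on the family of unramified twists of every such $\lambda_M$.

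A parameter $\varphi:W_F\times\SL_2\to\hat G$ is \emph{discrete} if its centralizer is finite modulo the center. We put
\[
\lambda_\varphi(w)=\varphi\bigl(w,\on{diag}(|w|^{1/2},|w|^{-1/2})\bigr).
\]
Composition with $\hat G\to\hat A_G$ gives a character $\omega_\varphi$ of $A_G(F)$. Let $\Phi_2^t(G,\omega)$ be the set of classes of tame discrete parameters with $\omega_\varphi=\omega$.

A discrete $\varphi$ is determined up to conjugacy by $\lambda_\varphi$. Indeed, after an unramified twist $\varphi(W_F)$ is bounded. The polar decomposition of $\lambda_\varphi(\Fr)$ then recovers $\varphi|_{W_F}$ and the semisimple member of the $\mathfrak{sl}_2$-triple, and the latter determines the triple up to conjugacy in the centralizer of $\varphi(W_F)$.

\subsection{Groups with connected center}\label{tilde}
Put $\tilde G=(G\times T)/Z_G$. This is a split group with connected center $T$. It contains $G$, and $Q=\tilde G/G$ is a split torus. The dual group of $\tilde G$ is a central extension of $\hat G$ by $\hat Q$.

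\begin{lemma}\label{lift}
(1) Every tame parameter $\varphi$ of $G$ lifts to a tame parameter $\tilde\varphi$ of $\tilde G$, which is discrete if and only if $\varphi$ is. Two tame lifts differ by the parameter of a depth zero character of $Q(F)$.

(2) Assume $p\nmid|W|$, and let $\pi$ be an irreducible representation of $G(F)$ of depth zero. Its central character extends to a depth zero character $\tilde\omega$ of $Z_{\tilde G}(F)$. The representation of $\tilde G(F)$ induced from the representation $\pi\tilde\omega$ of $G(F)Z_{\tilde G}(F)$ is a finite sum of irreducible representations of depth zero.
\end{lemma}
\begin{proof}
(1) The restriction to $\SL_2$ lifts uniquely, so its lift commutes with any lifts $x,y$ of $\varphi(\iota),\varphi(\Fr)$. We have $yxy^{-1}=x^qc$ with $c\in\hat Q$. Replace $x$ by $xd$, where $d\in\hat Q$ and $d^{q-1}=c$. Then $yxy^{-1}=x^q$, and the semisimple element $x$ has finite order prime to $p$. This gives the lift. The other assertions are clear.

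(2) The central character is trivial on $Z_G(F)\cap T(F)_{0+}$, so it extends as stated. The subgroup $G(F)Z_{\tilde G}(F)$ is open and normal of finite index. Since $p\nmid|\pi_0(Z_G)|$, the map $Z_{\tilde G}(F)_{0+}\to Q(F)_{0+}$ is onto. Hence $\tilde G(F)_{x,0+}=G(F)_{x,0+}Z_{\tilde G}(F)_{0+}$ for all points $x$ of the building, and the claim follows.
\end{proof}

\section{Stability and semisimple parameters}\label{review}

\subsection{Endoscopy}\label{large}
\begin{thm}[{Arthur \cite[Theorem 6.1]{A}; see also \cite[XI.4]{MW}}]\label{Arthur}
Let $G$ be split. A linear combination of discrete series characters is stable if it is constant on the stable classes of the elliptic set.
\end{thm}

\begin{thm}[Waldspurger \cite{W2}]\label{Wald}
Let $G'$ be an inner form of a split group, satisfying the hypothesis $(\mathrm{Hyp})_{\mathrm{endo}}(G')$ of \cite[7.1]{W2}.

(1) If $G'$ is split, then $e^0$ is very stable.

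(2) Let $H$ be a split endoscopic group of $G'$, with the $L$-embedding given by the inclusion of dual groups. The transfer of a stable virtual character of $H(F)$ of depth zero is a virtual character of $G'(F)$ of depth zero.
\end{thm}

Part (1) is equivalent to the statement that $e^0$ preserves stable virtual characters, since a function killed by all stable virtual characters is unstable \cite{A}.

We say that $p$ is \emph{large for $G$} if $p\nmid|W|$ and, for every Levi subgroup $M$ of $G$, Waldspurger's hypothesis holds for $M$, for the inner forms of $\tilde M$, and for the split elliptic endoscopic groups of $\tilde M$. This is a finite list of groups, and for each of them the hypothesis has the form $p\geq c\,(2+v_F(p))$.

\subsection{Semisimple parameters}
In this subsection $G$ is split and $p$ is arbitrary.

\begin{thm}[{Fargues--Scholze \cite[I.9]{FS}, Hansen \cite[Theorem 1.1]{Ha}}]\label{FS}
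There is an algebra map from $\mO(\Loc_{\hat G,F})$ to the Bernstein center under which $f$ acts on $\pi$ by $f(\lambda_\pi)$. Its image consists of very stable elements. The assignment $\pi\mapsto\lambda_\pi$ is compatible with character twists, with central characters, with normalized parabolic induction, and with restriction along homomorphisms that induce an isomorphism of adjoint groups.
\end{thm}

\begin{thm}[{Cotner \cite[Section 5]{Co}, Cotner--Feng \cite{CF}}]\label{CF}
If $\pi$ is irreducible of depth zero, then $\lambda_\pi$ is tame and $\lambda_\pi(\iota)$ lies in the class $\theta(\pi)$.
\end{thm}

Tameness is due to Dat--Lanard \cite{DL}. See also Fu \cite{Fu} for a different, conditional, proof of the theorem. Outside Section \ref{applications}, we use the value of $\lambda_\pi(\iota)$ only for the regular supercuspidal representations of DeBacker--Reeder \cite{DR}.

We define $\phi(f)$ by extending $f$ by zero to $\Loc_{\hat G,F}$, applying the map of Theorem \ref{FS}, and multiplying by $e^0$. If $e^0$ is very stable, then so is every $\phi(f)$.

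\begin{thm}[{Solleveld--Xu \cite[Theorem 1]{SX}}]\label{SX}
Let $\varphi$ be a tame discrete parameter, and let $\lambda_\varphi$ come from the irreducible parameter $\lambda_M\in X^t(M)$. There is a depth zero discrete series of $G(F)$ with cuspidal support $(M,\sigma)$, where $\sigma$ lies in the non-singular supercuspidal packet of $\lambda_M$. In particular $\theta(\sigma)$ is the class of $\lambda_M(\iota)$, and $A_M(F)$ acts on $\sigma$ by $\omega_{\lambda_M}$.
\end{thm}

This is the case of the trivial enhancement in parts (c), (e) and (f) of \emph{loc.\ cit.} The cuspidal support of $(\varphi,\mathrm{triv})$ in the sense of \cite{AMS} has underlying parameter $\lambda_M$, because trivial local systems occur in the ordinary Springer correspondence.

\section{Construction of stable characters}\label{construction}
In this section $G$ is a split group for which $e^0$ is very stable.

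\subsection{The Plancherel formula}
Let $M$ be a Levi subgroup and let $\mu$ be Harish-Chandra's function on the unitary discrete series of $M(F)$, relative to $G$. It is real analytic and not identically zero on each orbit of unitary unramified twists. It equals $1$ if $M=G$. For $z\in Z^0(G(F))$ and a unitary character $\omega$ of $A_M(F)$, put
\[
\Theta_{z,M,\omega}=\sum_{\sigma\in\Pi_2^0(M,\omega)}z(\sigma)\mu(\sigma)d(\sigma)\Theta_\sigma.
\]

\begin{lemma}\label{Plancherel}
If $z$ is stable, then every $\Theta_{z,M,\omega}$ is stable.
\end{lemma}
\begin{proof}
The Plancherel formula \cite[VIII.1.1]{W1} gives $\nu_z=\sum_Mc_M\nu_M$, where $M$ runs over the conjugacy classes of Levi subgroups, $c_M>0$, and
\[
\nu_M=\int i_M^G(\Theta_{z,M,\omega})\,d\omega .
\]
Only finitely many compact orbits of discrete series contribute. By the formula for induced characters, these identities therefore hold as identities of locally constant functions on the strongly regular set.

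We argue by descending induction on $M$. Let $\gamma,\gamma'$ be stably conjugate elements of the elliptic set of $M(F)$, strongly regular in $G$. If $L$ contains no conjugate of $M$, then $\nu_L$ vanishes at both. If $L$ strictly contains a conjugate of $M$, then $\nu_L(\gamma)=\nu_L(\gamma')$ by the induction hypothesis, since $i_L^G$ preserves stability. Hence $\nu_M(\gamma)=\nu_M(\gamma')$.

The function $z\mu d$ is invariant under $W(M)=N_G(M)/M$. With $D$ denoting the Weyl discriminant, this gives
\[
\nu_M(\gamma)=|W(M)|\,\bigl|D_M(\gamma)/D_G(\gamma)\bigr|^{1/2}\int\Theta_{z,M,\omega}(\gamma)\,d\omega .
\]
So the last integral has the same value at $\gamma$ and $\gamma'$. By local constancy this remains true if $\gamma,\gamma'$ are only strongly regular in $M$. Apply it to $a\gamma,a\gamma'$ for $a\in A_M(F)$:
\[
\int\omega(a)\bigl(\Theta_{z,M,\omega}(\gamma)-\Theta_{z,M,\omega}(\gamma')\bigr)\,d\omega=0 .
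\]
The difference in parentheses is continuous and compactly supported in $\omega$, so it vanishes by Fourier inversion. Theorem \ref{Arthur} completes the induction.
\end{proof}

\subsection{The characters $\Theta_\varphi$}
\begin{prop}\label{existence}
Let $\varphi$ be a tame discrete parameter of $G$.

(1) The set $\Pi_\varphi$ has a member with cuspidal support $(M,\sigma)$ such that $\lambda_\sigma\in X^t(M)$ is irreducible.

(2) The virtual character $\Theta_\varphi$ is non-zero and stable. Consequently
\[
|\Phi_2^t(G,\omega)|\leq\dim\mS(G,\omega).
\]
\end{prop}
\begin{proof}
(1) Suppose first that $Z_G$ is connected. Take $\lambda_M$ and $\sigma$ as in Theorem \ref{SX}. By compatibility with induction, it suffices to show $\lambda_\sigma=\lambda_M$. The argument is the one used for regular supercuspidals in \cite{Fu}.

Put $s=\lambda_M(\iota)$ and $n=\lambda_M(\Fr)$. Since $Z_M$ is connected, $\hat M_\der$ is simply connected, and so $\Cent_{\hat M}(s)$ is connected. The element $n$ normalizes this group and, as $\lambda_M$ is irreducible, has finitely many fixed points on its intersection with $\hat M_\der$. A semisimple automorphism of a non-trivial connected semisimple group has infinitely many fixed points. Hence $\Cent_{\hat M}(s)$ is a maximal torus, say $\hat T$, and $t\mapsto tnt^{-1}n^{-1}$ maps $\hat T$ onto $\hat T\cap\hat M_\der$.

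By Theorem \ref{CF} we may assume $\lambda_\sigma(\iota)=s$. Then $\lambda_\sigma(\Fr)=t'n$ with $t'\in\hat T$. Comparing central characters gives $t'\in\hat M_\der$. So $t'n$ is $\hat T$-conjugate to $n$, as required.

For general $G$, lift $\varphi$ to $\tilde G$ by Lemma \ref{lift}, and take a constituent of the restriction to $G(F)$ of the representation just obtained. Theorem \ref{FS} shows that it has the required properties.

(2) After an unramified twist, $\omega=\omega_\varphi$ is unitary. Choose $f\in\mO(\Loc^t_{\hat G,F})$ equal to $1$ at $\lambda_\varphi$ and to $0$ at the other parameters of members of $\Pi^0_2(G,\omega)$. Then $\Theta_\varphi=\Theta_{\phi(f),G,\omega}$ is stable by Lemma \ref{Plancherel}. The sets $\Pi_\varphi$ are non-empty by (1) and disjoint by Section \ref{parameters}, so the $\Theta_\varphi$ are linearly independent.
\end{proof}

\section{Elliptic characters of depth zero}\label{elliptic}
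In this section $G$ is split with connected center and $p$ is arbitrary. Thus $\hat G_\der$ is simply connected. Let $\Lambda=\{\nu(\varpi):\nu\in X_*(Z_G)\}$ and let $\omega$ be a depth zero character of $Z_G(F)$. After an unramified twist, we may and do assume that $\omega$ is trivial on $\Lambda$.

Put $X=X_*(T/Z_G)$, $\mA=X\otimes\bbR$ and $\tW=X\rtimes W$. The group $\tW$ acts on $\hat T$ through $W$. Let $\Omega\subset\tW$ be the stabilizer of the fundamental alcove. We have $\Omega\simeq H^1(F,G/Z_G)$, and $G_b$ denotes the inner twist attached to $b\in\Omega$.

\begin{definition}
An \emph{elliptic pair} consists of a tame parameter $\varphi$ and a semisimple element $\kappa\in\hat G_\der$ commuting with $\varphi$, such that $\Cent_{\hat G_\der}(\varphi,\kappa)$ is finite. We write $\mE(G,\omega)$ for the set of conjugacy classes of elliptic pairs with $\omega_\varphi=\omega$.
\end{definition}

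\begin{thm}\label{count}
We have $\sum_{b\in\Omega}\dim\mR(G_b,\omega)\leq|\mE(G,\omega)|$.
\end{thm}

We compute dimensions with the Euler form $\EP(V,V')=\sum_i(-1)^i\dim\on{Ext}^i(V,V')$. In the category of representations with a fixed unitary character of the split center, $\EP$ is the $L^2$-pairing of characters on the elliptic set \cite[III.4]{SS}, \cite{Be}. So for any union of blocks, the rank of $\EP$ is the dimension of the space of characters restricted to the elliptic set.

\subsection{Euler forms of Hecke algebras}\label{Hecke}
Let $R$ be a group acting by isometries on a Euclidean affine space $E$. Assume that a normal subgroup of finite index acts faithfully as a full lattice of translations. Call $w\in R$ \emph{elliptic} if $E^w$ is a point, and let $\el(R)$ be the number of elliptic conjugacy classes. If $K\subset R$ is a normal subgroup acting trivially on $E$, then clearly
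\begin{equation}\label{quotient}
\el(R)\leq|K|\,\el(R/K).
\end{equation}

Suppose that $R=W_a\rtimes\Gamma$, where $W_a$ acts faithfully as a group generated by reflections and $\Gamma$ is the stabilizer of a closed chamber $D$ of $W_a$. A \emph{Hecke algebra for $R$} is a crossed product
\[
\mH=\mH_a\rtimes\bbC[\Gamma,\natural].
\]
Here $\mH_a$ is the Iwahori--Hecke algebra of $W_a$ with positive $\Gamma$-invariant parameters $q_r$, and $\natural$ is a $2$-cocycle. We write $T_w$, $w\in R$, for the standard basis.

\begin{lemma}\label{EP}
The Euler form on finite dimensional $\mH$-modules has rank at most $\el(R)$.
\end{lemma}
\begin{proof}
Triangulate $E$ by the barycentric subdivision of the Voronoi decomposition for an $R$-orbit. The stabilizer $R_\fc$ of a simplex $\fc$ fixes it pointwise. Hence all the sets $E^w$, and also $D$, are subcomplexes. For $\fc\subset D$ we have $R_\fc=W_\fc\rtimes\Gamma_\fc$, with $W_\fc$ a finite standard parabolic subgroup. The corresponding subalgebras $\mH_{a,\fc}\subset\mH_\fc$ are semisimple.

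For an $\mH$-module $V$, consider the chain complex of $\mH$-modules
\[
K_i=\bigoplus_{\fc\subset D,\ \dim\fc=i}\mH_a\otimes_{\mH_{a,\fc}}V
\ \simeq\bigoplus_{\fc\in D/\Gamma,\ \dim\fc=i}\mH\otimes_{\mH_\fc}V .
\]
We claim that it resolves $V$. The summand at $\fc$ on the left is the sum of the spaces $T_w\otimes V$, with $w\in W_a$ minimal in $wW_\fc$. Filter by the length of $w$. The graded piece indexed by $w$ is the relative chain complex $C_\bullet(D,D_w)\otimes V$, where $D_w$ is the union of the faces of $D$ fixed by the right descents of $w$. If $w\neq1$, the descents generate a finite group, so these faces have a common point and $D_w$ is contractible. If $w=1$, then $D_w$ is empty. Since $D$ is convex, the claim follows. The $K_i$ are projective, so
\begin{equation}\label{EP formula}
\EP(V,V')=\sum_{\fc\in E/R}(-1)^{\dim\fc}\dim\Hom_{\mH_\fc}(V,V'),
\end{equation}
with representatives $\fc$ taken in $D$.

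Now deform the parameters to $q_r^t$, $0\leq t\leq1$. The algebras $\mH_\fc$ stay semisimple, so their irreducible characters vary continuously. Thus $V|_{\mH_\fc}$ deforms to a module $V_\fc$ over $\bbC[R_\fc,\natural]$. Multiplicities are continuous and integral, so the deformation is compatible with restriction, with conjugation by $\Gamma$, and with the dimensions in \eqref{EP formula}. Define $V_\fc$ for all simplices of $E$ by conjugation.

If $w$ has finite order, then $E^w$ is connected. So $a_V(w)=\on{tr}(T_w^{-1},V_\fc)$ and $b_{V}(w)=\on{tr}(T_w,V_\fc)$ do not depend on $\fc\subset E^w$. Expanding \eqref{EP formula} by characters and collecting conjugacy classes of elements of finite order gives
\[
\EP(V,V')=\sum_{[w]}e(w)\,a_V(w)\,b_{V'}(w),
\]
where $e(w)$ is the orbifold Euler characteristic of $E^w/\Cent_R(w)$. This orbifold is finitely covered by a compact torus of dimension $\dim E^w$. Hence $e(w)=0$ unless $w$ is elliptic.
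\end{proof}

We also need a known equality. If $\mH$ is the affine Hecke algebra of a semisimple root datum, with positive parameters, and $R$ is its extended affine Weyl group, then
\begin{equation}\label{EP equality}
\on{rank}\EP=\el(R).
\end{equation}
Indeed, scaling the parameters to $1$ preserves $\EP$, and for $\bbC[R]$ the rank is $\el(R)$ \cite[Section 3]{OS}. The resulting map of rational Grothendieck groups is bijective by \cite[Theorem 2.3.1 and Section 4.4]{S1}.

\subsection{The groups $H_s$}
Let $s\in\hat T$ be $W$-conjugate to $s^q$. Let $\Phi_s$ be the set of roots $\alpha$ of $G$ with $\alpha^\vee(s)=1$. Since $\hat G_\der$ is simply connected, the stabilizer $W_s$ of $s$ in $W$ is the Weyl group of $\Phi_s$. As $\Phi_{s^q}=\Phi_s$, there is a unique $\vartheta_s\in W$ which preserves the positive roots in $\Phi_s$ and sends $s$ to $s^q$.

Let $H_s$ be the unramified group with cocharacter lattice $X$, roots $\Phi_s$ and Frobenius action $\vartheta_s$. Its dual group is $\hat H_s=\Cent_{\hat G_\der}(s)$, and $H_1=G/Z_G$. Its extended affine Weyl group $\tW_s=X\rtimes W_s$ is the stabilizer of $s$ in $\tW$, and
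\[
\tW_s\vartheta_s=\{u\in\tW:u(s)=s^q\}.
\]
For an affine subspace $E\subset\mA$, let $W_{s,E}$ be the finite group generated by the reflections in the affine roots of $H_s$ that vanish on $E$. We abbreviate $W_{1,E}$ to $W_E$.

\begin{definition}
An \emph{$s$-datum} is a triple $y=(s,E,uW_{s,E})$ with $u\in\tW_s\vartheta_s$, such that $E$ is non-empty and is the set of common fixed points of the coset $uW_{s,E}$. We put
\[
R_y=\on{Stab}_{\tW}(y)/W_{s,E},\qquad K_y=\ker(R_y\to\on{Isom}(E)).
\]
Let $n_y$ be the number of cuspidal unipotent characters of a connected finite reductive group with the root system of $W_{s,E}$ and the Frobenius action $u$.
\end{definition}

By Lusztig's classification, $n_y$ depends only on these data and is unchanged on passing to the dual group. The action of $R_y$ on $E$ is of the kind considered in Section \ref{Hecke}.

Suppose that $H_s$ has anisotropic center. Let $\Omega_s\subset\tW_s$ be the stabilizer of the fundamental alcove of $H_s$. Let $B_s\subset\Omega_s$ represent the finite group of $\vartheta_s$-coinvariants of $\Omega_s$. The set $B_s$ indexes the pure inner twists $H_{s,b}$, and also the characters $\chi_b$ of the finite group $\hat Z_s=Z(\hat H_s)^{\vartheta_s}$.

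The standard parahoric subgroups of $H_{s,b}(F)$ correspond to the $b\vartheta_s$-stable sets $J$ of simple affine roots with $W_J$ finite. Call $J$ and $J'$ \emph{associate} if $gJ=J'$ for some $g$ in the centralizer $\tW_s^{b\vartheta_s}$. A pair $(b,J)$ defines the $s$-datum
\[
y(b,J)=(s,\ \mA^{b\vartheta_s}\cap\mA^{W_J},\ b\vartheta_sW_J).
\]

\begin{lemma}\label{dictionary}
This gives a bijection from pairs consisting of $b\in B_s$ and an association class of $J$ onto the $\tW_s$-orbits of $s$-data. Moreover $R_{y(b,J)}\simeq\{g\in\tW_s^{b\vartheta_s}:gJ=J\}$.
\end{lemma}
\begin{proof}
Let $(s,E,uW_{s,E})$ be an $s$-datum. Choose $x\in E$ such that every affine root vanishing at $x$ vanishes on $E$. After conjugation $x$ lies in the closed fundamental alcove, and then $W_{s,E}=W_J$ for some $J$. This group acts simply transitively on the alcoves around $x$. So exactly one element of $uW_J$ stabilizes the fundamental alcove. It has the form $b\vartheta_s$ with $b\in\Omega_s$, and after conjugation by $\Omega_s$ we have $b\in B_s$. This proves surjectivity. The class of $b$ in the coinvariants depends only on the orbit.

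Suppose that $g\in\tW_s$ carries $y(b,J)$ to $y(b,J')$. There is a unique $g'\in W_{J'}g$ with $g'J=J'$. The elements $g'b\vartheta_sg'^{-1}$ and $b\vartheta_s$ lie in the same coset of $W_{J'}$ and both preserve $J'$, so they are equal. This proves injectivity and, for $J'=J$, the last assertion.
\end{proof}

\subsection{Reduction to unipotent representations}
We recall three results, in the notation of Lemma \ref{dictionary}.

\smallskip
(a) \emph{Depth zero types} \cite{MP}, \cite[Theorem 7.12]{M1}, \cite{M2}. For $b\in\Omega=B_1$ and $J$ as above, let $L_J$ be the reductive quotient of the parahoric subgroup of $G_b(F)$, and put $R_J=R_{y(b,J)}$. Consider the cuspidal irreducible representations $\tau$ of $L_J(\bbF_q)$ on which $Z_G(\bbF_q)$ acts through $\omega$. The category of depth zero representations of $G_b(F)$ with central character $\omega$ is a product indexed by $J$ up to association and $\tau$ up to $R_J$. The factor for $(J,\tau)$ is the module category of a Hecke algebra for the stabilizer $R_{J,\tau}$. This algebra is the quotient of Morris's algebra in which $\Lambda$ acts trivially.

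\smallskip
(b) \emph{Unipotent types} \cite[Section 1]{Lu2}, \cite[Section 3]{S2}. Let $H_s$ have anisotropic center and let $y=y(b,J)$. The group $R_y$ fixes each of the $n_y$ cuspidal unipotent representations of the parahoric subgroup of $H_{s,b}(F)$. Each of them gives $|K_y|$ Bernstein blocks. Each such block is the module category of an affine Hecke algebra with positive parameters and extended affine Weyl group $R_y/K_y$. As $J$ runs over association classes, every unipotent block occurs once.

Write $\mR^{un}(H_{s,b})$ for the space of unipotent virtual characters restricted to the elliptic set. By \eqref{EP equality} and Lemma \ref{dictionary},
\begin{equation}\label{unipotent dimension}
\sum_{b\in B_s}\dim\mR^{un}(H_{s,b})=\sum_{y\in\{s\text{-data}\}/\tW_s}n_y\,|K_y|\,\el(R_y/K_y).
\end{equation}

\smallskip
(c) \emph{Jordan decomposition} \cite[Proposition 5.1]{Lu1}, \cite[Theorem 3.2.22]{GM}. Let $L$ be a connected reductive group over $\bbF_q$. Consider the rational Lusztig series of a semisimple element of the dual group $L^*$. Let $C^\circ$ be its connected centralizer and $C$ the group of rational points of its component group. The series maps onto the set of $C$-orbits of unipotent characters of $C^\circ(\bbF_q)$, with fibers of size at most $|C|$. A character is cuspidal if and only if its image is cuspidal and the centers of $C^\circ$ and $L^*$ have the same split rank.

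\smallskip
Let $\Sigma_\omega$ be a set of representatives for the $W$-orbits of those $s\in\hat T$ such that $s$ is conjugate to $s^q$, the center of $H_s$ is anisotropic, and the image of $s$ in $\hat Z_G$ is $\theta(\omega)$.

\begin{prop}\label{to unipotent}
We have
\[
\sum_{b\in\Omega}\dim\mR(G_b,\omega)\leq\sum_{s\in\Sigma_\omega}\ \sum_{b\in B_s}\dim\mR^{un}(H_{s,b}).
\]
\end{prop}
\begin{proof}
By (a) and Lemma \ref{EP}, the left side is at most $\sum_{(b,J)}N(b,J)$, where $J$ is taken up to association and
\[
N(b,J)=\sum_{\tau\bmod R_J}\el(R_{J,\tau}).
\]
This is the number of $R_J$-orbits of pairs $(\tau,w)$ with $w\in R_J$ elliptic and $w\tau\simeq\tau$. Sort these pairs by the rational series $\mathfrak s$ of $\tau$, and write $\mathfrak s_{cusp}$ for its set of cuspidal members. We obtain
\begin{equation}\label{series bound}
N(b,J)\leq\sum_{\mathfrak s\bmod R_J}|\mathfrak s_{cusp}|\,\el(R_{J,\mathfrak s}).
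\end{equation}

Write $y(b,J)=(1,E,bW_E)$. The classes of pairs consisting of a maximal torus of $L_J$ and a character of its rational points correspond to the $W_E$-orbits of pairs $(s,u)\in\hat T\times bW_E$ with $u(s)=s^q$. The rational series correspond to the $W_E$-orbits of pairs $(s,uW_{s,E})$; see \cite[Section 9]{BR}. Both correspondences are $R_J$-equivariant. The condition on the central character says that $s$ maps to $\theta(\omega)$.

Let $\mathfrak s$ correspond to $(s,uW_{s,E})$, and put $y=(s,E,uW_{s,E})$. In (c), the group $C^\circ$ has Weyl group $W_{s,E}$ and Frobenius action $u$, and $C$ is
\[
C_y=\on{Stab}_{W_E}(y)/W_{s,E}.
\]
The common fixed set of $uW_{s,E}$ contains $E$, and the rank condition in (c) says that the two have the same dimension. Hence $\mathfrak s_{cusp}$ is empty unless $y$ is an $s$-datum. In that case
\[
|\mathfrak s_{cusp}|\leq n_y|C_y|,\qquad R_{J,\mathfrak s}=R_y/C_y,\qquad C_y\subset K_y .
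\]
By \eqref{quotient}, the term of $\mathfrak s$ in \eqref{series bound} is at most
\[
n_y\,|C_y|\,\el(R_y/C_y)\leq n_y\,|K_y|\,\el(R_y/K_y).
\]

The $\tW$-orbit of $y$ determines the orbit of $(1,E,uW_E)$. By Lemma \ref{dictionary} it therefore determines $b$ and the association class of $J$, and then also the $R_J$-orbit of $\mathfrak s$. So each $\tW$-orbit of data occurs at most once.

Finally, suppose that the center of $H_s$ is not anisotropic. Then $W_s$ and $\vartheta_s$ fix a non-zero vector of $\mA$. Translation by this vector preserves $E$ and commutes with $R_y$, so $R_y$ has no elliptic elements. Thus only $s\in\Sigma_\omega$ contribute, and \eqref{unipotent dimension} finishes the proof.
\end{proof}

\subsection{Unipotent representations and elliptic pairs}
Fix $s\in\Sigma_\omega$. For an unramified parameter $\varphi:W_F\times\SL_2\to{}^LH_s$, put $S_\varphi=\Cent_{\hat H_s}(\varphi)$. Let $\mE_s$ be the set of $\hat H_s$-classes of pairs $(\varphi,\kappa)$, with $\varphi$ unramified, $\kappa\in S_\varphi$ semisimple, and $\Cent_{S_\varphi}(\kappa)$ finite.

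Let $\hat H_{sc}$ be the simply connected cover of the adjoint group of $\hat H_s$. Let $\tilde S_\varphi\subset\hat H_{sc}$ be the preimage of $S_\varphi/\hat Z_s$. For $b\in B_s$, fix a character $\xi_b$ of $Z(\hat H_{sc})$ which agrees on $Z(\hat H_{sc})^{\vartheta_s}$ with the pullback of $\chi_b$. We use the following part of the correspondence for unipotent representations, which extends Lusztig's work \cite{Lu2} on adjoint groups.

\begin{thm}[{Solleveld \cite[Theorem 1]{S2}}]\label{unipotent LLC}
The irreducible tempered unipotent representations $\pi(\varphi,\rho)$ of $H_{s,b}(F)$ are parametrized by the classes of pairs $(\varphi,\rho)$, where $\varphi$ is bounded and unramified and $\rho$ is an irreducible representation of $\pi_0(\tilde S_\varphi)$ on which $Z(\hat H_{sc})$ acts by $\xi_b$.

Suppose that such a $\varphi$ factors through a Levi subgroup ${}^LM$. Then ${}^LM$ corresponds to a Levi subgroup $M$ of $H_{s,b}$. View the enhancements $\rho_M$ for $M$ as representations of the component group of the part of $\tilde S_\varphi$ lying over $\hat M$. The representation induced from $\pi^M(\varphi,\rho_M)$ is the sum of the $\pi(\varphi,\rho)$, each taken with the multiplicity of $\rho_M$ in $\rho$.
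\end{thm}

\begin{prop}\label{unipotent bound}
We have $\sum_{b\in B_s}\dim\mR^{un}(H_{s,b})\leq|\mE_s|$.
\end{prop}
\begin{proof}
Properly induced characters vanish on the elliptic set. By the Langlands classification and Theorem \ref{unipotent LLC}, $\mR^{un}(H_{s,b})$ is therefore spanned by the restrictions of
\[
\Theta_b(\varphi,\tilde\kappa)=\sum_\rho\on{tr}\rho(\tilde\kappa)\,\Theta_{\pi(\varphi,\rho)},
\]
with $\varphi$ bounded and $\tilde\kappa\in\tilde S_\varphi$ semisimple. Let $\kappa\in S_\varphi$ have the same image as $\tilde\kappa$ in $S_\varphi/\hat Z_s$. Up to a scalar, $\Theta_b(\varphi,\tilde\kappa)$ depends only on the conjugacy class of $(\varphi,\kappa\hat Z_s)$.

Suppose that $\Cent_{S_\varphi}(\kappa)$ is infinite. This group is reductive, so it contains a non-trivial torus. The centralizer of that torus in ${}^LH_s$ is a Levi subgroup \cite[3.5]{Bo}, proper because $\hat Z_s$ is finite. It contains $\kappa$ and the image of $\varphi$. By Theorem \ref{unipotent LLC}, $\Theta_b(\varphi,\tilde\kappa)$ is either an empty sum or induced from $\sum_{\rho_M}\on{tr}\rho_M(\tilde\kappa)\Theta_{\pi^M(\varphi,\rho_M)}$. So it vanishes on the elliptic set.

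The group $\hat Z_s$ acts on $\mE_s$ by multiplying $\kappa$. We have shown that each orbit contributes at most one dimension to $\mR^{un}(H_{s,b})$, and that there are no other contributions. Let $a\in\hat Z_s$ fix the class of $(\varphi,\kappa)$, so that $g\kappa g^{-1}=a\kappa$ for some $g\in S_\varphi$. Choose $\tilde g\in\tilde S_\varphi$ corresponding to $g$. The commutator $\tilde a=[\tilde g,\tilde\kappa]$ is central in $\hat H_{sc}$ and maps to $a$. It is fixed by $\vartheta_s$, since $\varphi(\Fr)$ changes $\tilde g$ and $\tilde\kappa$ only by central factors. Thus
\[
\Theta_b(\varphi,\tilde\kappa)=\Theta_b(\varphi,\tilde a\tilde\kappa)=\chi_b(a)\,\Theta_b(\varphi,\tilde\kappa).
\]
So an orbit contributes only for those $b$ for which $\chi_b$ is trivial on its stabilizer. The number of such $b$ is the size of the orbit. Summing over the orbits gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
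For $s\in\Sigma_\omega$, choose $n_s\in\hat G_\der$ which represents $\vartheta_s$ and preserves a pinning of $\hat H_s$. Let $(\varphi',\kappa)\in\mE_s$ and write $\varphi'(\Fr)=h\rtimes\Fr$. Define a tame parameter $\varphi$ of $G$ by
\[
\varphi(\iota)=s,\qquad\varphi(\Fr)=hn_s,\qquad\varphi|_{\SL_2}=\varphi'|_{\SL_2}.
\]
Then $\Cent_{\hat G_\der}(\varphi)=S_{\varphi'}$. Also $\omega_\varphi=\omega$, since $\varphi(\Fr)\in\hat G_\der$ and $\omega$ is trivial on $\Lambda$. Because $\hat G=\hat G_\der Z(\hat G)$, this defines an injection $\bigsqcup_{s\in\Sigma_\omega}\mE_s\to\mE(G,\omega)$. Now apply Propositions \ref{to unipotent} and \ref{unipotent bound}.
\end{proof}

\section{Stable packets and the depth zero stable Bernstein center}\label{center}
In this section $p$ is large for $G$.

\subsection{Endoscopic transfer}
Let $G$ and $\omega$ be as in Section \ref{elliptic}. Let $\mK\subset\hat T\cap\hat G_\der$ represent the finitely many conjugacy classes of semisimple $\kappa\in\hat G_\der$ whose centralizer has the same semisimple rank as $\hat G$. The group $\Cent_{\hat G}(\kappa)$ is connected. The split group $G_\kappa$ dual to it is an elliptic endoscopic group of every $G_b$, and $A_{G_\kappa}=Z_G$. The element $\kappa=1$ gives $G$ itself.

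A pair $(\varphi,\kappa)$ is elliptic exactly when $\kappa$ is conjugate to an element of $\mK$ and $\varphi$ is discrete as a parameter of $G_\kappa$. Therefore
\begin{equation}\label{pairs}
|\mE(G,\omega)|=\sum_{\kappa\in\mK}|\Phi_2^t(G_\kappa,\omega)|.
\end{equation}

\begin{prop}\label{transfer}
Endoscopic transfer defines an injective linear map
\[
\bigoplus_{\kappa\in\mK}\mS(G_\kappa,\omega)\longrightarrow\bigoplus_{b\in\Omega}\mR(G_b,\omega).
\]
\end{prop}
\begin{proof}
Fix transfer factors $\Delta_\kappa$ for $(G_\kappa,G)$, omitting the term $\Delta_{IV}$ \cite{LS}. They are invariant under simultaneous translation of both arguments by $Z_G(F)$. Indeed, only the term $\Delta_{III_2}$ could change. The cocycle defining it compares two $L$-embeddings which both send $W_F$ into $\hat G_\der\times W_F$. So the cocycle has values in $\hat G_\der$, and its character is trivial on $Z_G(F)$.

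Let $\delta\in G(F)$ be strongly regular with centralizer $S$. An element $\delta'\in G_b(F)$ stably conjugate to $\delta$ has an invariant $\on{inv}(\delta,\delta')\in H^1(F,S/Z_G)$. Every class arises in this way for some $b$ and $\delta'$, because $\Omega=H^1(F,G/Z_G)$. If $\gamma\in G_\kappa(F)$ matches $\delta$, then $\kappa$ is transported to a Galois invariant element $\kappa_\gamma$ of the dual torus of $S/Z_G$. The formula
\[
\Delta_{\kappa,b}(\gamma,\delta')=\Delta_\kappa(\gamma,\delta)\,\langle\on{inv}(\delta,\delta'),\kappa_\gamma\rangle^{-1}
\]
defines a transfer factor for $(G_\kappa,G_b)$ \cite[Section 2]{Ka}.

Let $(\Theta_\kappa)_\kappa$ be in the source, and let $\Theta_b$ be the sum of the transfers of the $\Theta_\kappa$ to $G_b$. Then
\begin{equation}\label{character identity}
|D_G(\delta)|^{1/2}\Theta_b(\delta')=\sum_{\kappa,\gamma}\Delta_\kappa(\gamma,\delta)\,|D_{G_\kappa}(\gamma)|^{1/2}\,\Theta_\kappa(\gamma)\,\langle\on{inv}(\delta,\delta'),\kappa_\gamma\rangle^{-1},
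\end{equation}
where $\gamma$ runs over the stable classes in $G_\kappa(F)$ matching $\delta$. By Theorem \ref{Wald}, $\Theta_b$ is a virtual character of depth zero. By the first paragraph it has central character $\omega$. So the map is well defined.

Suppose that all $\Theta_b$ vanish on the elliptic sets, and let $\delta$ be elliptic. The stabilizer of $\kappa$ in $W$ is the Weyl group of $G_\kappa$. Hence $\kappa_\gamma$ determines both $\kappa\in\mK$ and the stable class of $\gamma$. Since $S/Z_G$ is anisotropic, Tate--Nakayama duality shows that distinct $\kappa_\gamma$ give distinct characters of $H^1(F,S/Z_G)$. By linear independence of characters, \eqref{character identity} forces $\Theta_\kappa(\gamma)=0$ for all $\kappa$ and $\gamma$.

As $G$ is split, every strongly $G$-regular elliptic element of $G_\kappa(F)$ matches some elliptic $\delta$. These elements are dense in the elliptic set of $G_\kappa(F)$, so $\Theta_\kappa$ vanishes on that set. The orthogonality relations for discrete series give $\Theta_\kappa=0$.
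\end{proof}

\subsection{Stable packets}
\begin{thm}\label{packets}
Let $G$ be split and let $p$ be large for $G$.

(1) For every $\omega$, the $\Theta_\varphi$ with $\varphi\in\Phi_2^t(G,\omega)$ form a basis of $\mS(G,\omega)$.

(2) The non-empty sets $\Pi_\varphi$, for $\varphi$ tame and discrete, partition the depth zero discrete series of $G(F)$.
\end{thm}
\begin{proof}
(1) Suppose first that $Z_G$ is connected. We may take $\omega$ as in Section \ref{elliptic}. Proposition \ref{existence}, Proposition \ref{transfer}, Theorem \ref{count} and \eqref{pairs} give
\[
\sum_{\kappa}|\Phi_2^t(G_\kappa,\omega)|\leq\sum_\kappa\dim\mS(G_\kappa,\omega)\leq\sum_b\dim\mR(G_b,\omega)\leq\sum_{\kappa}|\Phi_2^t(G_\kappa,\omega)| .
\]
The second sum is finite, and the first inequality holds term by term. So each term is an equality. The term $\kappa=1$ proves (1).

Now let $G$ be arbitrary and let $0\neq\Theta\in\mS(G,\omega)$. The elements $\phi(f)$ and the translations by $Z_G(F)$ preserve stability. So we may assume that all constituents of $\Theta$ have the same parameter $\lambda$ and the same central character. Extend the latter to $\tilde\omega$ as in Lemma \ref{lift}, and induce $\Theta\tilde\omega$ to $\tilde G(F)$. The result $\tilde\Theta$ is a combination of depth zero discrete series characters.

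Being stable, $\Theta$ is invariant under conjugation by $\tilde G(F)$. Hence $\tilde\Theta$ is a positive multiple of the extension by zero of $\Theta\tilde\omega$. The subgroup $G(F)Z_{\tilde G}(F)$ is the preimage of a subgroup of $Q(F)$, so it is a union of stable classes. Thus $\tilde\Theta$ is stable. By the case already treated, $\Theta$ is a linear combination of restrictions $\Theta_{\tilde\varphi}|_{G(F)}$.

If $\varphi$ is the image of $\tilde\varphi$, then all constituents of $\Theta_{\tilde\varphi}|_{G(F)}$ have parameter $\lambda_\varphi$. So we may keep only the terms with $\lambda_\varphi=\lambda$. This condition determines $\varphi$. By Lemma \ref{lift} and compatibility with twists, all tame lifts $\tilde\varphi$ of $\varphi$ give the same restriction. Therefore every stable combination with parameter $\lambda$ is a multiple of this one restriction. The non-zero character $\Theta_\varphi$ is such a combination, so $\Theta\in\bbC\Theta_\varphi$.

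(2) We may assume that $\omega$ is unitary. By Lemma \ref{Plancherel}, the sum $\Theta_{e^0,G,\omega}$ of $d(\pi)\Theta_\pi$ over all $\pi\in\Pi_2^0(G,\omega)$ is stable. All its coefficients are non-zero, so by (1) each $\pi$ lies in some $\Pi_\varphi$.
\end{proof}

\begin{remark}
The proof shows that for large $p$ equality holds in Theorem \ref{count} and the map of Proposition \ref{transfer} is bijective.
\end{remark}

\subsection{The stable center}
\begin{thm}\label{main}
Let $G$ be split and let $p$ be large for $G$. Then $\phi$ is an isomorphism of algebras from $\mO(\Loc^t_{\hat G,F})$ onto $Z^{st,0}(G(F))$. In particular, every stable element of $Z^0(G(F))$ is very stable.
\end{thm}
\begin{proof}
The image of $\phi$ is very stable by Theorems \ref{Wald} and \ref{FS}.

Let $\lambda\in X^t(G)$ come from an irreducible $\lambda_M$. We regard $\lambda_M$ as a discrete parameter of $M$ which is trivial on $\SL_2$. By Proposition \ref{existence} there exists $\sigma\in\Pi_{\lambda_M}$, and the constituents of $i_M^G\sigma$ have depth zero and parameter $\lambda$. Hence $\phi$ is injective.

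Let $z\in Z^{st,0}(G(F))$. We claim that $\sigma\mapsto z(\sigma)$ is constant on $\Pi_\varphi$, for every Levi subgroup $M$ and every tame discrete parameter $\varphi$ of $M$. Suppose first that $\omega_\varphi$ is unitary, and let $\chi$ be a unitary unramified character of $M(F)$. Apply Lemma \ref{Plancherel} to $z$ and to $e^0$, and then Theorem \ref{packets} to $M$. We find that both $z\mu$ and $\mu$ are constant on the packet $\chi\Pi_\varphi$. Let $\sigma,\sigma'\in\Pi_\varphi$. Since $\mu(\chi\sigma)\neq0$ for a dense set of unitary $\chi$, we get $z(\chi\sigma)=z(\chi\sigma')$ on that set. Both sides are regular functions of $\chi$, so they agree for all unramified $\chi$. This proves the claim for every $\varphi$.

For $\lambda\in X^t(G)$ coming from an irreducible $\lambda_M$, define
\[
f(\lambda)=z(\sigma),\qquad\sigma\in\Pi_{\lambda_M}.
\]
This is independent of $\sigma$ by the claim. It is independent of $(M,\lambda_M)$, because that pair is unique up to conjugacy and parameters are compatible with conjugation. The function $f(\chi\lambda_M)=z(\chi\sigma)$ is regular in $\chi$. By Section \ref{parameters}, $f\in\mO(\Loc^t_{\hat G,F})$.

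To prove $z=\phi(f)$, it suffices to compare their values on a depth zero supercuspidal representation $\tau$ of a Levi subgroup $L$. By Theorem \ref{packets}, $\tau$ lies in a packet $\Pi_\varphi$ of $L(F)$. By Proposition \ref{existence}, this packet has a member $\pi$ with cuspidal support $(M,\sigma)$ such that $\lambda_\sigma$ is irreducible. Viewing all parameters in $X^t(G)$, we obtain
\[
z(\tau)=z(\pi)=z(\sigma)=f(\lambda_\sigma)=f(\lambda_\pi)=f(\lambda_\tau).
\]
The last term is the value of $\phi(f)$ on $\tau$.
\end{proof}

\section{Applications}\label{applications}
Let $G$ be split, semisimple and simply connected. Following \cite{C}, the stable center $Z^{st}(L(\bbF_q))$ of a finite reductive group consists of the central elements whose value on an irreducible representation depends only on its Deligne--Lusztig parameter. The maps $\Psi$ and $\zeta$ are characterized by formulas which make sense over any local field. For a compatible family $(z_P)$ indexed by the standard parahoric subgroups, $\Psi((z_P))$ acts on $\pi^{P^+}$ through $z_P$. For $h\in Z^{st}(G(\bbF_q))$, the element $\zeta(h)$ acts on $\pi$ by $h(\theta(\pi))$.

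\begin{thm}\label{application}
Let $p$ be large for $G$. An element in the image of $\Psi$ is stable if and only if it lies in the image of $\zeta$.
\end{thm}
\begin{proof}
By Theorem \ref{CF}, $\zeta(h)=\phi(f)$ with $f(\lambda)=h(\lambda(\iota))$. So $\zeta(h)$ is stable.

Conversely, let $z=\Psi((z_P))$ be stable. By Theorem \ref{main}, $z=\phi(f)$ for some $f$. The element $z$ takes finitely many values on irreducible representations, and every point of $X^t(G)$ is the parameter of a depth zero representation. So $f$ takes finitely many values, and is therefore locally constant.

Let $P_0$ be the standard hyperspecial parahoric subgroup and let $\pi$ be irreducible of depth zero. By Lemma \ref{lift}, $\pi$ occurs in an irreducible depth zero representation $\tilde\pi$ of $\tilde G(F)$. The class $\theta(\tilde\pi)$ is the parameter of some irreducible representation of $\tilde G(\bbF_q)$. Choose an irreducible representation $\tilde\pi'$ of $\tilde G(F)$ containing its inflation, and a constituent $\pi'$ of $\tilde\pi'|_{G(F)}$ with non-zero $P_0^+$-invariants.

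By Theorem \ref{CF} we may assume $\lambda_{\tilde\pi}(\iota)=\lambda_{\tilde\pi'}(\iota)$. The tame parameters with this value at $\iota$ form a torsor under its centralizer, which is connected. Hence $\lambda_\pi$ and $\lambda_{\pi'}$ lie in the same connected component of $\Loc^t_{\hat G,F}$, and $\theta(\pi)=\theta(\pi')$. It follows that
\[
z(\pi)=z(\pi')=z_{P_0}(\theta(\pi'))=z_{P_0}(\theta(\pi)).
\]
Thus $z=\zeta(z_{P_0})$.
\end{proof}

\begin{thebibliography}{DHKM}

\bibitem[A]{A} J. Arthur, On local character relations, Selecta Math. (N.S.) 2 (1996), 501--579.

\bibitem[ACR]{ACR} A.-M. Aubert, D. Ciubotaru, B. Romano, A nonabelian Fourier transform for tempered unipotent representations, Compos. Math. 161 (2025).

\bibitem[AMS]{AMS} A.-M. Aubert, A. Moussaoui, M. Solleveld, Generalizations of the Springer correspondence and cuspidal Langlands parameters, Manuscripta Math. 157 (2018), 121--192.

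\bibitem[BC]{BC} S. Bhattacharya, T.-H. Chen, A description of the integral depth-$r$ Bernstein center, arXiv:2407.15128.

\bibitem[Be]{Be} R. Bezrukavnikov, Homological properties of representations of $p$-adic groups related to geometry of the group at infinity, arXiv:math/0406223.

\bibitem[BKV]{BKV} R. Bezrukavnikov, D. Kazhdan, Y. Varshavsky, A categorical approach to the stable center conjecture, Ast\'erisque 369 (2015), 27--97.

\bibitem[BL]{BL} S. Bhattacharya, S. Li, Stability of certain elements in the Bernstein center, arXiv:2610.33327.

\bibitem[Bo]{Bo} A. Borel, Automorphic $L$-functions, Proc. Sympos. Pure Math. 33, part 2 (1979), 27--61.

\bibitem[BR]{BR} C. Bonnaf\'e, R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, Publ. Math. IH\'ES 97 (2003), 1--59.

\bibitem[C]{C} T.-H. Chen, Towards the depth zero stable Bernstein center conjecture, arXiv:2303.13454.

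\bibitem[CF]{CF} S. Cotner, T. Feng, Local Langlands functoriality for Yu's supercuspidals I, II, arXiv:2609.16381, arXiv:2609.16387.

\bibitem[Co]{Co} S. Cotner, Modular functoriality for finite groups, arXiv:2609.17060.

\bibitem[DHKM]{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, Moduli of Langlands parameters, J. Eur. Math. Soc. 27 (2025).

\bibitem[DL]{DL} J.-F. Dat, T. Lanard, Depth zero representations over $\overline{\mathbb Z}[1/p]$, Algebra Number Theory 20 (2026).

\bibitem[DR]{DR} S. DeBacker, M. Reeder, Depth-zero supercuspidal $L$-packets and their stability, Ann. of Math. 169 (2009), 795--901.

\bibitem[FS]{FS} L. Fargues, P. Scholze, Geometrization of the local Langlands correspondence, Ast\'erisque 466 (2026).

\bibitem[Fu]{Fu} C. Fu, Depth-zero local Langlands via shtukas in mixed characteristic, arXiv:2610.16445.

\bibitem[GM]{GM} M. Geck, G. Malle, The character theory of finite groups of Lie type: a guided tour, Cambridge University Press, 2020.

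\bibitem[Ha]{Ha} D. Hansen, Excursion operators and the stable Bernstein center, Forum Math. Pi 14 (2026), e10.

\bibitem[Ka]{Ka} T. Kaletha, Supercuspidal $L$-packets via isocrystals, Amer. J. Math. 136 (2014), 203--239.

\bibitem[Ko]{Ko} R. Kottwitz, Tamagawa numbers, Ann. of Math. 127 (1988), 629--646.

\bibitem[LS]{LS} R. Langlands, D. Shelstad, On the definition of transfer factors, Math. Ann. 278 (1987), 219--271.

\bibitem[Lu1]{Lu1} G. Lusztig, On the representations of reductive groups with disconnected centre, Ast\'erisque 168 (1988), 157--166.

\bibitem[Lu2]{Lu2} G. Lusztig, Classification of unipotent representations of simple $p$-adic groups, Int. Math. Res. Not. (1995), 517--589.

\bibitem[M1]{M1} L. Morris, Tamely ramified intertwining algebras, Invent. Math. 114 (1993), 1--54.

\bibitem[M2]{M2} L. Morris, Level zero $G$-types, Compos. Math. 118 (1999), 135--157.

\bibitem[MP]{MP} A. Moy, G. Prasad, Jacquet functors and unrefined minimal $K$-types, Comment. Math. Helv. 71 (1996), 98--121.

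\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, Stabilisation de la formule des traces tordue, Progr. Math. 316--317, Birkh\"auser, 2016.

\bibitem[OS]{OS} E. Opdam, M. Solleveld, Homological algebra for affine Hecke algebras, Adv. Math. 220 (2009), 1549--1601.

\bibitem[R]{R} M. Reeder, Euler--Poincar\'e pairings and elliptic representations of Weyl groups and $p$-adic groups, Compos. Math. 129 (2001), 149--181.

\bibitem[S1]{S1} M. Solleveld, On the classification of irreducible representations of affine Hecke algebras with unequal parameters, Represent. Theory 16 (2012), 1--87.

\bibitem[S2]{S2} M. Solleveld, A local Langlands correspondence for unipotent representations, Amer. J. Math. 145 (2023), 673--719.

\bibitem[Sh]{Sh} F. Shahidi, A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups, Ann. of Math. 132 (1990), 273--330.

\bibitem[SS]{SS} P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat--Tits building, Publ. Math. IH\'ES 85 (1997), 97--191.

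\bibitem[SX]{SX} M. Solleveld, Y. Xu, Hecke algebras and local Langlands correspondence for non-singular depth-zero representations, arXiv:2411.19846.

\bibitem[V]{V} S. Varma, Some comments on the stable Bernstein center, preprint, 2024.

\bibitem[W1]{W1} J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, J. Inst. Math. Jussieu 2 (2003), 235--333.

\bibitem[W2]{W2} J.-L. Waldspurger, Repr\'esentations et quasi-caract\`eres de niveau $0$; endoscopie, J. \'Ec. polytech. Math. 8 (2021); numbering as in arXiv:1811.02241.

\bibitem[W3]{W3} J.-L. Waldspurger, Espaces $FC(\mathfrak g(F))$ et endoscopie, preprint, 2021.

\bibitem[Z]{Z} X. Zhu, Tame categorical local Langlands correspondence, arXiv:2504.07482.

\end{thebibliography}
\end{document}
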